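\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{defi}{Definition}[section]
\newtheorem{theo}[defi]{Theorem}
\newtheorem{prop}[defi]{Proposition}
\newtheorem{lem}[defi]{Lemma}
\newtheorem{ass}[defi]{Assumption}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\e}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\la}{\lambda}
\newcommand{\g}{\gamma}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title{Higher-order resonances and blow-up of small solutions to quasilinear Klein-Gordon equations on the circle}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For almost every mass, small smooth solutions of Hamiltonian quasilinear Klein-Gordon equations on the circle are known to live longer than any negative power of the size of the data. We prove that they need not be global. For $u_{tt}-u_{xx}+m^2u=uu_{xx}+\frac12u_x^2$ and a large class of similar equations, and for all masses outside a set of Hausdorff dimension zero, every Sobolev ball around the origin contains an open set of data that blow up in finite time. The cause is a harmonic of high order, generated by the nonlinearity, which travels exactly at the characteristic speed.
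\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

We consider, on $\T=\R/2\pi\Z$, the quasilinear Klein-Gordon equation
\begin{equation}\label{KG}
\pa_t^2u-c(u)\,\pa_x\big(c(u)\pa_xu\big)+m^2u=0,\qquad (u,\pa_tu)|_{t=0}=(u_0,u_1).
\end{equation}
The mass $m$ is positive and $c(0)=1$. The equation is Hamiltonian, with energy
\[
H=\frac12\int_\T\big(u_t^2+c(u)^2u_x^2+m^2u^2\big)\,dx .
\]
The energy keeps small solutions small in $L^\infty$, but gives no pointwise control of their derivatives.

For $m=0$ it is classical that small waves may steepen and break. A positive mass creates dispersion, which opposes steepening. On the circle there is no decay in time, but normal forms show that for almost every $m$ small smooth solutions are \emph{almost global} \cite{De1}. Whether they are global has, to our knowledge, remained open. We show that they need not be.

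The idea comes from Lu's work \cite{Lu} on Klein-Gordon systems in geometric optics, which builds on \cite{LT}. It is shown there that a solution whose fundamental harmonics are harmless can be destabilized by a higher harmonic, provided that this harmonic is characteristic and that its interaction coefficient is non-zero. In \cite{Lu} the system is semilinear, and the third harmonic is made characteristic by the choice of the constants and of the wavenumber. Here the equation is given. We use a harmonic of arbitrarily high order and tune it by means of the amplitude. It resonates with the characteristic curves themselves, and the outcome is a singularity.

\subsection{Klein-Gordon equations}\label{sec:KG}

The model case is $c(u)^2=1+u$, that is
\begin{equation}\label{model}
u_{tt}-u_{xx}+m^2u=u\,u_{xx}+\tfrac12u_x^2 .
\end{equation}
More generally, let $c(u)=1+c_1u+c_2u^2+\dots$ be real analytic near $0$. For $n\ge2$, set $\Lambda_n=(n^2-1)/(2n)$ and let $\Phi_n(z)=1+O(z)$ be the formal power series solving
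\begin{equation}\label{Phi}
z\pa_z\Big(z\pa_z-n-\frac1n\Big)\Phi_n=\Lambda_n^2\,\big(c(z)^2-1\big)\Phi_n .
\end{equation}
We denote by $G_n$ the coefficient of $z^n$ in
\begin{equation}\label{Gn}
c'(z)\,\Phi_n(z)\,\exp\Big(-\Lambda_n\int_0^z\frac{c(y)-1}{y}\,dy\Big).
\end{equation}

\begin{ass}\label{ass}
(i) $c'(0)\neq0$. (ii) $c-1$ is not an odd function. (iii) $G_n\ne0$ for infinitely many $n$.
\end{ass}

Condition (iii) is mild. Indeed $G_n-(n+1)c_{n+1}$ is a polynomial in $c_1,\dots,c_n$, so the functions violating (iii) lie in a countable union of finite-dimensional families.

The assumption holds whenever $c^2=1-\sum_{i\ge1}q_iu^i$ with $q_1>0$ and all $q_i\ge0$. In that case $c_1<0$, $c_2<0$ and $c_l\le0$ for all $l\geq1$. By \eqref{Phi}, the coefficients of $\Phi_n$ are positive up to order $n$, and those of the exponential in \eqref{Gn} are non-negative. Hence $G_n<0$. The change $u\to-u$ replaces $c(u)$ by $c(-u)$ and $G_n$ by $(-1)^{n+1}G_n$. In particular \eqref{model} satisfies Assumption \ref{ass}.

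\subsection{Structure of the paper}

Section \ref{sec:back} reviews earlier work and Section \ref{sec:ideas} describes the mechanism. The results are stated in Section \ref{sec:results}. In Section \ref{sec:wkb} we find the resonance and build an approximate solution. In Section \ref{sec:proof} we prove the blow-up. Appendix \ref{app} contains the facts on Hill's equation that we need.

\subsection{Background}\label{sec:back}

\subsubsection{Long-time existence}

Almost global existence for semilinear Hamiltonian Klein-Gordon equations is due to Bambusi \cite{Ba} in one dimension, and to Bambusi, Delort, Gr\'ebert and Szeftel \cite{BDGS} on Zoll manifolds. Delort treated quasilinear equations on the circle \cite{De1}, including \eqref{model}, and on spheres \cite{De2}. His result says that for almost every $m$, any $N$ and $s$ large, data of size $\eta$ in $H^{s+1}\times H^s$ have a lifespan at least of order $\eta^{-N}$. See \cite{FM} for recent work on longer time scales. These results do not decide whether the lifespan is finite.

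\subsubsection{Growth of norms and singularities}

Blow-up of small periodic solutions without mass goes back to Lax \cite{Lax} and to Klainerman and Majda \cite{KM}. The massless version of \eqref{KG} is the variational wave equation, whose singularities were found by Glassey, Hunter and Zheng \cite{GHZ}. We use their Riemann variables and their Riccati equation, together with the energy and momentum laws exploited by Bressan and Zheng \cite{BZ}.

For dispersive equations on tori, the instability results for small data that we know concern the growth of Sobolev norms. Arbitrarily large finite growth was obtained in \cite{CKSTT}, and for quasilinear Schr\"odinger equations in \cite{MM,CGIS}. Unbounded orbits were recently constructed by Chen \cite{Ch1,Ch2} for the cubic half-wave and Schr\"odinger equations. For the Kirchhoff equation, Ghisi and Gobbino \cite{GG} obtained finite-time blow-up with an external force and a specially constructed nonlinearity.

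The closest of these works is that of Maspero and Murgante \cite{MM}, where a resonant transport term drives energy to high frequencies over a finite time. That an attracting characteristic amplifies linear waves is an older observation; see \cite{CK} for moving boundaries and \cite{CS} for internal waves.

\subsection{Higher-order resonances and blow-up}\label{sec:ideas}

\subsubsection{The resonance}

Equation \eqref{KG} has the exact solution $\e\cos mt$. We add to it a right-going wave of wavenumber $k$ and amplitude $\mu\ll\e$. Through the nonlinearity this wave acquires harmonics with frequencies close to $\sqrt{k^2+m^2}-nm$, for $n\in\Z$. For suitable large $k$ and $n$, we can tune $\e$ so that the $n$-th harmonic moves exactly with the left-going characteristics. One of these characteristics then attracts its neighbours at a rate $\kappa=|\Gamma|\mu$, where $\Gamma$ is an interaction coefficient.

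The coefficient $\Gamma$ vanishes to order $n$ in $\e$, and its leading term is a multiple of $G_n$. We compute it by keeping only the top harmonic at each order, as is done for spectral gaps in \cite{LK} and for Stokes waves in \cite{BCMV}. The same analytic function $\Gamma$ serves a whole range of masses, so one Taylor coefficient suffices.

\subsubsection{Bounds for the perturbation}

We place a narrow bump on the attracting characteristic. Its slope grows like $e^{\kappa t}$, until the Riccati term takes over. Since the bump is small in a high Sobolev norm, this takes a time of order $\kappa^{-1}|\ln\mu|$.

The difficulty is to control the solution for so long. A plain energy estimate gives a growth rate of order $\mu$ with a constant much larger than $|\Gamma|$, which is useless. We prove instead that the energy norm of the perturbation grows at most like $e^{3\kappa t/4}$, more slowly than its slope. This bound requires no pointwise control of derivatives, so it holds up to the singular time.

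\section{Description of the results}\label{sec:results}

Assumption \ref{ass} is in force from now on. Changing $u$ into $-u$ if necessary, we suppose $c'(0)>0$. The letter $K$ denotes constants that may change from line to line.

\subsection{Notations}

We write $\langle\cdot\rangle$ for the mean of a $2\pi$-periodic function of $t$, and set
\begin{gather*}
U(t)=\e\cos t,\qquad \g(t)=c(U(t)),\qquad \tau(t)=\int_0^t\g,\qquad \bar c(\e)=\langle\g\rangle,\\
a(\e)=\tfrac12\big\langle\g^{-1}\big\rangle-\tfrac12\big\langle|(\g^{-1/2})'|^2\big\rangle,\qquad h(\e)=a(\e)\,\bar c(\e).
\end{gather*}
These averages are even and analytic in $\e$. By Assumption \ref{ass}(ii), $\bar c$ is not constant. Expanding,
\[
\bar c=1+\tfrac12c_2\e^2+O(\e^4),\qquad a=\tfrac12+\big(\tfrac3{16}c_1^2-\tfrac14c_2\big)\e^2+O(\e^4),
\]
so that $h=\frac12+\frac3{16}c_1^2\e^2+O(\e^4)$. We fix $\e_0>0$ such that $c$ is analytic with $\frac12\le c\le2$ and $c'>0$ on $[-2\e_0,2\e_0]$, and such that $\frac12\le h\le\frac9{16}$ and $h'>0$ on $(0,\e_0]$.

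For an integer $s\geq2$ and data in $H^{s+1}\times H^s$ with $|u_0|<2\e_0$, let $T_*$ be the lifespan of the solution in that class, subject to $|u|<2\e_0$. We use the classical local theory \cite{Ka}: solutions are unique, depend continuously on the data, and are smooth if the data are. If $T_*<\infty$ and $\sup|u|<2\e_0$, then
\begin{equation}\label{blow}
\limsup_{t\to T_*}\|(u_t,u_x)(t)\|_{L^\infty}=\infty .
\end{equation}
Indeed, as long as $(u_t,u_x)$ is bounded, the second derivatives solve a linear system with bounded coefficients along the characteristics; see \eqref{Riem}.

For $k\in\mathbb N$ and $\varpi>0$, the function $u(mt/\sqrt\varpi,kx)$ solves \eqref{KG} if and only if
\begin{equation}\label{resc}
u_{tt}-\varpi\la^2c(u)\big(c(u)u_x\big)_x+\varpi u=0,\qquad \la=k/m .
\end{equation}
For $\varpi=1$, the $j$-th Fourier mode of the linearization of \eqref{resc} at $U$ solves Hill's equation
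\begin{equation}\label{Hill}
f''+(\rho^2\g^2+1)f=0,\qquad \rho=|j|\la .
\end{equation}
A solution is a \emph{normalized Floquet solution with exponent} $\nu\in\R\setminus\frac12\Z$ if $e^{-i\nu t}f$ is $2\pi$-periodic, $\im(\bar ff')=1$ and $f(0)>0$. Since $\g$ is even, it satisfies $f(-t)=\overline{f(t)}$.

\begin{defi}\label{def}
Let $M\ge2$. A pair $(\la,\e)$ with $\la>0$ and $0<\e\le\e_0$ is \emph{$M$-resonant} if the following conditions hold.
\begin{itemize}
\item[(a)] For every $j\ge1$, equation \eqref{Hill} has a normalized Floquet solution $f_j$ with exponent $\nu_j$, and $\sup_j j^2\,\|j\la\g|f_j|^2-1\|_{C^1}<\infty$.
\item[(b)] $\nu_1+\la\bar c\in\Z$, and $\Gamma:=\la\big\langle c'(U)e^{i\la\tau}f_1\big\rangle\neq0$.
\item[(c)] For all choices of signs, $\nu_{j+1}\pm\nu_j\pm\nu_1\notin\Z$ for $j\ge1$, and $\nu_j\pm j\nu_1\notin\Z$ for $2\le j\le M$.
\end{itemize}
\end{defi}

In (b), the function being averaged is periodic, and $\Gamma$ is real by symmetry. We set
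\[
v_1(t,x)=\re\big(e^{ix}\overline{f_1(t)}\big).
\]

\subsection{Statement of the results}

Resonant pairs are available for nearly all masses, and each of them carries an accurate approximate solution.

\begin{prop}\label{prop:res}
There is a set $\mathcal N\subset(0,\infty)$ of Hausdorff dimension zero with the following property. For $m\notin\mathcal N$, $M\ge2$ and any interval $I\subset(0,\e_0]$ of positive length, there exist $k\in\mathbb N$ and $\e\in I$ such that $(k/m,\e)$ is $M$-resonant.
\end{prop}

\begin{prop}\label{prop:wkb}
Let $(\la,\e)$ be $M$-resonant. For small $\mu>0$ there exist $\varpi=1+O(\mu^2)$ and a smooth function $u^a$ on $\R\times\T$ which solves \eqref{resc} with a right-hand side $\mathsf e=O(\mu^M)$, and satisfies
\begin{equation}\label{ua}
u^a=U+\mu v_1+O(\mu^{3/2})\qquad\text{for }0\le t\le\mu^{-3/2}.
\end{equation}
The estimates hold uniformly in $(t,x)$, and for each derivative.
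\end{prop}

Our main result is the following.

\begin{theo}\label{th}
Under Assumption \ref{ass}, let $m\notin\mathcal N$ and let $s\geq2$ be an integer.
\begin{itemize}
\item Every interval $I\subset(0,\e_0]$ of positive length contains an amplitude $\e$ such that, for all small $\mu>0$, there are smooth data at distance at most $K\mu$ from $(\e,0)$ in $H^{s+1}\times H^s$ whose solution satisfies \eqref{blow} and
\[
T_*\le K\mu^{-1}|\ln\mu|,\qquad \sup_{t<T_*}\|u(t)-\e\cos mt\|_{H^1}\le K\mu|\ln\mu| .
\]
Here $K$ does not depend on $\mu$.
\item Every ball centered at $0$ in $H^{s+1}\times H^s$ contains a non-empty open set of data for which $T_*<\infty$ and \eqref{blow} holds.
\end{itemize}
\end{theo}

We add three comments.
\begin{itemize}
\item Since $s$ is arbitrary and the set of data is open, trigonometric polynomials that blow up accumulate at $0$ in the $C^\infty$ topology. For almost every mass, small solutions of \eqref{model} are thus almost global by \cite{De1}, but not all global.
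\item Taking data that depend on one variable, we obtain arbitrarily small blowing-up solutions of $u_{tt}-c(u)\operatorname{div}(c(u)\nabla u)+m^2u=0$ on $\T^d$, for every $d$.
\item We do not know whether $\mathcal N$ can be taken empty, and we give no explicit bound on $T_*$ in terms of the size of the data. The proof uses that $c$ depends on $u$. It does not cover speeds that depend only on $u_x$.
\end{itemize}

\section{Proof of Propositions \ref{prop:res} and \ref{prop:wkb}}\label{sec:wkb}

We fix an integer $p\geq4$, and let $\nu^\sharp(\rho,\e)=\rho\bar c+a/\rho+O(\rho^{-3})$ be the explicit approximate exponent of Lemma \ref{lem:Hill}. In Sections \ref{sec:curves} to \ref{sec:mass}, $n$ is a large integer and constants are independent of $n$ and $j$.

\subsection{The resonance curves}\label{sec:curves}

For $|\e|\le\e_0$ and $\frac1{4n}\le\beta\le\frac3{4n}$, let $\la=(\frac n2-\beta)/\bar c(\e)$. Then $n/5\le\la\le n$ and
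\[
\nu^\sharp(\la,\e)-\frac n2=-\beta+\frac{2h}{n}+O(n^{-3})\in\Big[\frac1{5n},\frac1n\Big].
\]
Lemma \ref{lem:Hill} applies with $\rho=\la$ and provides $f_1$ and $\nu_1$, analytic in $(\beta,\e)$. The resonance condition $\nu_1+\la\bar c=n$ reads
\[
2\beta=\nu_1-\la\bar c=\frac{2h(\e)}{n-2\beta}+O(n^{-3}),
\]
where the remainder is estimated in $C^1$ with respect to $(\beta,\e)$. It has a unique solution $\beta_n(\e)$, which is analytic on $[-\e_0,\e_0]$ and satisfies
\begin{equation}\label{beta}
\beta_n=\frac hn+O(n^{-3})\quad\text{in }C^1 .
\end{equation}
We write $\la_n(\e)$ and $\Gamma_n(\e)$ for the corresponding values of $\la$ and $\Gamma$. On this curve $\nu_1=\frac n2+\beta_n$.

\subsection{The interaction coefficient}

\begin{lem}\label{lem:Gamma}
If $G_n\ne0$, then $\Gamma_n$ has finitely many zeros in $[0,\e_0]$.
\end{lem}

\begin{proof}
Since $\Gamma_n$ is analytic, it suffices to find one non-zero Taylor coefficient. At $\e=0$ we have $\nu_1^2=\la^2+1$ and $\nu_1+\la=n$, hence $\la=\Lambda_n$ and $2\nu_1=n+\frac1n$.

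Consider the power series $F=\sum_l\e^lF_l(t)$ in which each $F_l$ is a trigonometric polynomial of degree at most $l$. They form an algebra. Let $F^\flat(z)=\sum_l F_{l,-l}\,(2z)^l$, where $F_{l,-l}$ is the coefficient of $e^{-ilt}$ in $F_l$. The map $F\mapsto F^\flat$ is an algebra homomorphism. It sends $U$ to $z$ and a function of $\e$ alone to its value at $0$, and $(\pa_tF)^\flat=-iz\pa_zF^\flat$.

The periodic function $P=e^{-i\nu_1t}f_1$ solves
\[
(\pa_t+i\nu_1)^2P+(\la^2\g^2+1)P=0 .
\]
At $\e=0$ the operator is $\pa_t^2+i(n+\frac1n)\pa_t$, which annihilates no $e^{ilt}$ with $l\in\Z\setminus\{0\}$. By induction on the order in $\e$, $P$ belongs to the algebra, and $P_0$ is a positive constant. Applying $\flat$ to the equation gives $P^\flat=P_0\Phi_n$, by \eqref{Phi}. Similarly, $\tilde\tau=\tau-\bar ct$ belongs to the algebra and $\tilde\tau^\flat=i\int_0^z(c(y)-1)\,dy/y$. Therefore
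\[
\Gamma_n(\e)=\la\big\langle e^{int}c'(U)\,P\,e^{i\la\tilde\tau}\big\rangle=\Lambda_nP_0\,G_n\,(\e/2)^n+O(\e^{n+1}).\qedhere
\]
\end{proof}

\subsection{Choice of the mass and proof of Proposition \ref{prop:res}}\label{sec:mass}

Fix $M$ and compact intervals $I\subset(0,\e_0]$ and $J\subset(0,\infty)$ of positive length. It suffices to show that the set $\mathcal N(M,I,J)$ of masses $m\in J$ for which the conclusion fails has dimension zero, since $\mathcal N$ is a countable union of such sets. Let $0<\vartheta<1$, choose $p$ with $(p-1)\vartheta\geq3$, and take $n$ large with $G_n\neq0$.

Set $\theta_j(\e)=\nu^\sharp(j\la_n(\e),\e)-jn/2$. By \eqref{beta},
\[
\theta_j=-\frac hn\Big(j-\frac2j\Big)+O(jn^{-3})\quad\text{in }C^1 .
\]
For every $j\ge1$, the numbers $j-\frac2j$ and $2j+1-\frac2j-\frac2{j+1}\pm1$ have modulus between $j/2$ and $4j$. Since $h'>0$ on $I$, the three functions
\begin{equation}\label{three}
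2\theta_j,\qquad \theta_{j+1}+\theta_j+\beta_n,\qquad \theta_{j+1}+\theta_j-\beta_n
\end{equation}
are monotone on $I$, with derivatives of modulus between $j/(Kn)$ and $Kj/n$.

Let $B_n$ be the set of $\e\in I$ at which $\Gamma_n$ vanishes, or at which, for some $j$, one of the functions \eqref{three} lies within $(j\la_n)^{-p}$ of an integer. Each $j$ contributes a set covered by at most $Kj$ intervals of length $K(jn)^{1-p}$. By Lemma \ref{lem:Gamma}, the $\vartheta$-dimensional Hausdorff content of $B_n$ is at most $K\sum_jj(jn)^{-3}\le Kn^{-3}$.

We claim that $(\la_n(\e),\e)$ is $M$-resonant for $\e\in I\setminus B_n$. Condition (a) follows from Lemma \ref{lem:Hill}, and (b) holds by construction. The same lemma gives $\nu_j=jn/2+\theta_j+O((j\la)^{-p-7})$, whence $\nu_{j+1}+\nu_j\pm\nu_1\notin\Z$. For the remaining conditions, set
\[
d_j=\nu_j-j\la\bar c=\frac a{j\la}+O\big((j\la)^{-3}\big),\qquad a\ge\tfrac14 .
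\]
Using $\nu_1+\la\bar c=n$, we find
\begin{align*}
\nu_{j+1}-\nu_j+\nu_1-n&=d_{j+1}-d_j, &\nu_{j+1}-\nu_j-\nu_1&=d_{j+1}-d_j-d_1,\\
\nu_j+j\nu_1-jn&=d_j, &\nu_j-j\nu_1&=d_j-jd_1 .
\end{align*}
For $n$ large, these numbers are non-zero and of modulus less than $1$, for all $j\ge1$ in the first line and for $2\le j\le M$ in the second. The claim follows.

Since $\bar c$ is not constant on $I$, the interval $\la_n(I)$ has length at least $n/K$. Hence every $m\in J$ equals $k/\la_n(\e)$ for some $k\le Kn$ and $\e\in I$. If $m\in\mathcal N(M,I,J)$, this $\e$ lies in $B_n$. The maps $\e\mapsto k/\la_n(\e)$, $k\le Kn$, are uniformly Lipschitz, so $\mathcal N(M,I,J)$ has $\vartheta$-dimensional content at most $Kn^{-2}$. By Assumption \ref{ass}(iii) we may let $n\to\infty$. As $\vartheta$ is arbitrary, Proposition \ref{prop:res} is proved.

\subsection{The approximate solution and proof of Proposition \ref{prop:wkb}}

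We use a Lindstedt expansion. We seek $u^a(t,x)=W(t,x-\tilde\nu t)$, where $W(t,\psi)$ is real, $2\pi$-periodic in both variables and even under $(t,\psi)\to(-t,-\psi)$. The equation
\[
(\pa_t-\tilde\nu\pa_\psi)^2W-\varpi\la^2c(W)\pa_\psi\big(c(W)\pa_\psi W\big)+\varpi W=0
\]
respects this symmetry. We set
\[
W=U+\sum_{l=1}^{M-1}\mu^lW_l,\qquad \varpi=1+\sum_{l=2}^{M-1}\mu^l\varpi_l,\qquad\tilde\nu=\nu_1+\sum_{l=1}^{M-2}\mu^l\tilde\nu_l,
\]
where $W_l$ has degree at most $l$ in $\psi$, and $W_1(t,x-\nu_1t)=v_1(t,x)$. The equation holds at orders $0$ and $1$. At order $l\ge2$ it reads
\begin{equation}\label{casc}
\mathcal MW_l+\varpi_lU-2\tilde\nu_{l-1}\pa_\psi(\pa_t-\nu_1\pa_\psi)W_1=F_l,
\end{equation}
where $\mathcal M=(\pa_t-\nu_1\pa_\psi)^2-\la^2\g^2\pa_\psi^2+1$. The source $F_l$ is determined by the previous steps. It is smooth, even, and of degree at most $l$ in $\psi$.

On the $j$-th harmonic in $\psi$, $\mathcal M$ is a self-adjoint ordinary differential operator on periodic functions, conjugate to \eqref{Hill} by $e^{ij\nu_1t}$. It is invertible for $2\le|j|\le M$, by (c). Since $2\nu_1\notin\Z$, its kernel among real even functions of degree at most $M$ is spanned by $U$ and $W_1$.

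The functions $U$ and $\pa_\psi(\pa_t-\nu_1\pa_\psi)W_1$ are orthogonal to $W_1$ and $U$ respectively. The mean of $-2W_1\pa_\psi(\pa_t-\nu_1\pa_\psi)W_1$ equals $-\im(\bar f_1f_1')=-1$. Thus the two solvability conditions in \eqref{casc} determine $\varpi_l$ and $\tilde\nu_{l-1}$, and we then solve for a smooth even $W_l$.

The source $F_2$ is quadratic in $W_1$, so it contains only the harmonics $0,\pm2$. Hence $\tilde\nu_1=0$ and $u^a=U+\mu v_1+O(\mu^2+\mu^3t)$. This proves Proposition \ref{prop:wkb}.

\section{Proof of Theorem \ref{th}}\label{sec:proof}

We fix $M=6s+5$ and an $M$-resonant pair, and work with \eqref{resc} for $0\le t\le\mu^{-3/2}$. Constants may depend on the pair, but not on $\mu$ or $t$. Integrals over $\T$ are taken with respect to $dx/2\pi$. We set
\[
\kappa=|\Gamma|\mu .
\]

\subsection{Preparation}

\subsubsection{Riemann variables}

Let $C=\la\sqrt\varpi\,c(u)$ and $b=c'(u)/(4c(u))$, which is positive. With $R_\pm=u_t\pm Cu_x$ and $D_\pm=\pa_t\mp C\pa_x$, equation \eqref{resc} gives
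\begin{equation}\label{Riem}
D_\pm R_\pm=\pm b(R_+^2-R_-^2)-\varpi u,\qquad D_\pm u=R_\mp,\qquad \pa_xC=2b(R_+-R_-).
\end{equation}
A superscript $a$ denotes the same objects built from $u^a$. We set
\[
v=u-u^a,\qquad w=v_t,\qquad r_\pm=R_\pm-R_\pm^a=w\pm Cv_x\pm(C-C^a)u^a_x .
\]
Since $\pa_xR^a_\pm$ and $R_+^a-R_-^a$ are $O(\mu)$, subtraction gives
\begin{equation}\label{r}
D_\pm r_\pm=\pm b\big(2R_+^ar_+-2R_-^ar_-+r_+^2-r_-^2\big)+g_\pm,
\end{equation}
where
\[
g_\pm=\pm(C-C^a)\pa_xR_\pm^a\pm(b-b^a)\big((R_+^a)^2-(R_-^a)^2\big)-\varpi v-\mathsf e=-v+O(\mu|v|+\mu^M).
\]
Multiplying by $2r_\pm$ and using the formula for $\pa_xC$, we obtain
\begin{equation}\label{r2}
\pa_t(r_\pm^2)\mp\pa_x(Cr_\pm^2)=2b(R_+^a+R_-^a)r_\pm^2-4bR_\mp^ar_+r_-\pm2b\,(r_+^2r_--r_+r_-^2)+2r_\pm g_\pm .
\end{equation}

\subsubsection{The resonant harmonic}

Let $\xi=x+\la\tau(t)$. By (b), there is a function $\Pi(t,\xi)$, smooth and $2\pi$-periodic in both variables, such that
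\begin{equation}\label{Pi}
\la c'(U)v_1=\Gamma\cos\xi+(\pa_t\Pi)(t,\xi),\qquad\Pi(0,\cdot)=0 .
\end{equation}
We set $\phi_+(t,x)=-(\pa_\xi\Pi)(t,x+\la\tau(t))$. The other family of characteristics is not resonant. Indeed, $c'(U)e^{-i\la\tau}f_1$ has Floquet exponent $\nu_1-\la\bar c\equiv2\nu_1\not\equiv0$ modulo $1$, so it has a bounded primitive. Therefore the equation $(\pa_t+\la\g\pa_x)\phi_-=\la c'(U)\pa_xv_1$ has a solution which is bounded together with its derivatives. By \eqref{ua},
\begin{equation}\label{phi}
\mu D^a_+\phi_++\pa_xC^a=-\mu\Gamma\sin\xi+O(\mu^{3/2}),\qquad \mu D_-^a\phi_--\pa_xC^a=O(\mu^{3/2}).
\end{equation}

\subsubsection{Floquet coordinates}

Let $V=(v,w)$. We denote by $\|V\|$ its norm in $H^1\times L^2$, by $\|V\|_*$ its norm in $L^2\times H^{-1}$, and we set
\[
Z=\|V\|+\mu^{M-2}.
\]
Suppose $\|V\|\le\mu^2$. Write $c(cu_x)_x=(\int_0^uc^2)_{xx}-cc'u_x^2$, and use \eqref{ua} and $L^1\subset H^{-1}$. This gives
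\begin{equation}\label{v}
v_{tt}-\la^2\g^2v_{xx}+v=F,\qquad \|F-\mu\mathcal Lv\|_{H^{-1}}\le K\mu^{3/2}Z,
\end{equation}
where $\mathcal Lv=2\la^2\g c'(U)\big((v_1v_x)_x-v_1v\big)$. In Fourier variables,
\begin{equation}\label{L}
(\widehat{\mathcal Lv})_j=-\la^2\g c'(U)\big((j^2-j+1)\bar f_1\hat v_{j-1}+(j^2+j+1)f_1\hat v_{j+1}\big).
\end{equation}
Set $f_0=e^{it}$, $f_{-j}=f_j$ and $y_j=f_j\hat w_j-f_j'\hat v_j$. Then
\begin{equation}\label{y}
\hat v_j=\tfrac i2\big(\bar f_jy_j-f_j\overline{y_{-j}}\big),\qquad y_j'=f_j\hat F_j .
\end{equation}

Let $[j]=\max(1,|j|)$. The quadratic form $E_0(t;V)=2\sum_j[j]\,|y_j|^2$ is conserved when $F=0$. With $N_j=|f_j|^2$ we have $|f_j'|^2=(1+N_j'^2/4)/N_j$ and
\[
E_0=2\sum_j[j]\Big(N_j|\hat w_j|^2-N_j'\re(\hat v_j\overline{\hat w_j})+|f_j'|^2|\hat v_j|^2\Big).
\]
By (a), $E_0$ is equivalent to $\|V\|^2$ and $\sum_j[j]^{-1}|y_j|^2$ is equivalent to $\|V\|_*^2$, uniformly in $t$. Again by (a),
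\begin{equation}\label{E0}
E_0=\mathcal E_0+Q(t;V,V),\qquad \mathcal E_0=\frac2{\la\g}\int\Big(w^2+\la^2\g^2v_x^2+\frac{\g'}\g vw\Big),
\end{equation}
where $Q$ is a symmetric bilinear form with $|Q(t;V,V')|\le K\|V\|_*\|V'\|_*$. Set $\ell_0=\g'/(2\la\g^2)$. When $F=0$, differentiation gives
\begin{equation}\label{B0}
\frac{d}{dt}\mathcal E_0=B_0:=\int\Big(4\ell_0'-\frac4{\la\g}\Big)vw-4\ell_0v^2,
\end{equation}
so that $\frac d{dt}Q=-B_0$ in that case. For general $F$ we therefore have
\begin{equation}\label{Q}
\frac d{dt}Q(t;V,V)=-B_0+2Q\big(t;V,(0,F)\big).
\end{equation}

\subsection{An upper bound}

\begin{prop}\label{prop:up}
For $\mu$ small, any smooth solution on $[0,T']$, $T'\le\mu^{-3/2}$, with $\|V\|\le\mu^2$ on that interval satisfies
\[
Z(t)\le Ke^{3\kappa t/4}Z(0),\qquad 0\le t\le T' .
\]
\end{prop}

The proof rests on two lemmas, stated under the same hypotheses.

\begin{lem}\label{lem:en}
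There is a functional $E$, equivalent to $\|V\|^2$ uniformly in $t$ and $\mu$, such that
\[
\frac{dE}{dt}\le\kappa E+K\mu\|V\|\,\|V\|_*+K\mu^{3/2}Z^2 .
\]
\end{lem}

\begin{proof}
We write $\mathcal R$ for any quantity bounded by $K(\mu\|V\|\|V\|_*+\mu^{3/2}Z^2)$. This includes $\|V\|^3$ and $\mu^M\|V\|$. Define
\[
\alpha^a_\pm=\frac{1+\mu\phi_\pm}{C^a},\qquad \alpha_\pm(t,x,u)=\frac{\alpha_+^a+\alpha_-^a}2\pm\frac{C^a}{2C(u)}(\alpha_+^a-\alpha_-^a).
\]
Then $\alpha_\pm=\alpha_\pm^a$ at $u=u^a$, and $\pa_u\alpha_\pm=\mp2b(\alpha_+-\alpha_-)$.

We multiply \eqref{r2} by $\alpha_\pm$, add and integrate. Since $D_\pm u=R_\mp^a+r_\mp$, the terms that are cubic in $r_\pm$ are
\[
\pa_u\alpha_+\,r_+^2r_-+\pa_u\alpha_-\,r_+r_-^2+2b(\alpha_+-\alpha_-)(r_+^2r_--r_+r_-^2)=0 .
\]
In the remaining coefficients we replace $u$ by $u^a$, at a cost $K\|v\|_{L^\infty}\|V\|^2$. Using $D^a_\pm C^a=4b^aC^aR^a_\mp$ and $r_++r_-=2w$, we get
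\begin{equation}\label{e1}
\frac d{dt}\int\sum_\pm\alpha_\pm r_\pm^2=\int\Big(\sum_\pm\frac{\mu D_\pm^a\phi_\pm\pm(1+\mu\phi_\pm)\pa_xC^a}{C^a}\,r_\pm^2-4\ell\,r_+r_--\frac4{\la\g}vw\Big)+\mathcal R .
\end{equation}
Here $\ell=b^a(\alpha_+^aR_-^a+\alpha_-^aR_+^a)$, which equals $\ell_0+O(\mu)$ in $C^1$.

Next we remove the term $r_+r_-$. By \eqref{r}, $2w_t=C\pa_x(r_+-r_-)+g_++g_-$. We also have $2Cv_x=r_+-r_-+O(\mu|v|)$ and $\pa_x(\ell C)=O(\mu+|v_x|)$. An integration by parts yields
\begin{equation}\label{e2}
\frac d{dt}\int\ell\,vw=\int\big(\ell\,r_+r_-+\ell_0'vw-\ell_0v^2\big)+\mathcal R .
\end{equation}

We define
\[
E=\int\Big(\sum_\pm\alpha_\pm r_\pm^2+4\ell\,vw\Big)+Q(t;V,V).
\]
By \eqref{E0}, $E=E_0+O(\mu\|V\|^2)$, which gives the equivalence. We add \eqref{e1}, four times \eqref{e2}, and \eqref{Q}. The terms $r_+r_-$ cancel, and so do the two copies of $B_0$. The term $Q(t;V,(0,F))$ is of type $\mathcal R$ by \eqref{v}. With \eqref{phi} there remains
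\[
\frac{dE}{dt}=-\mu\Gamma\int\sin\xi\;\frac{r_+^2}{C^a}+\mathcal R .
\]
Finally $\int r_+^2/C^a\le E+K\|V\|\|V\|_*+K\mu\|V\|^2$.
\end{proof}

The second term in Lemma \ref{lem:en} has a large constant, but it involves a weaker norm. That norm grows at most linearly.

\begin{lem}\label{lem:low}
Let $L>0$, $[t_0,t_1]\subset[0,T']$ with $t_1-t_0\le L/\mu$, and $Z_*=\sup_{[t_0,t_1]}Z$. For $t\in[t_0,t_1]$,
\[
\|V(t)\|_*\le K\big(1+\mu(t-t_0)\big)Z(t_0)+o(1)Z_* .
\]
Here $K$ is independent of $L$, and $o(1)\to0$ as $\mu\to0$ with $L$ fixed, uniformly with respect to $t_0$ and the solution.
\end{lem}

\begin{proof}
Fix $j$. By \eqref{v}, \eqref{L} and \eqref{y}, the derivative $y_j'$ is, up to $O(\mu^{3/2}Z_*)$, a sum of terms $\mu\,g(t)y_i$ and $\mu\,g(t)\overline{y_{-i}}$ with $|i-j|=1$. Each $g$ is a periodic function times $e^{i\omega t}$, where $\omega$ is of the form $\nu_{|j|}\pm\nu_1\pm\nu_{|i|}$ and $\nu_0=1$.

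If $g$ has a bounded primitive, we integrate by parts and use $y_i'=O(\mu Z_*)$. Such a term contributes $O(\mu Z_*)$ to $y_j(t)-y_j(t_0)$, with a constant depending on $j$ and $L$. By (c), this covers all terms with $i\ne0$ and $j\ne0$. Since $2\nu_1\notin\Z$, it also covers the coupling between $y_0$ and $y_{-1}$. The remaining terms are
\[
\mu\la^2\g c'(U)|f_1|^2e^{it}\im y_1\ \text{ in }y_0',\qquad \mu\la^2\g c'(U)|f_1|^2\im(e^{-it}y_0)\ \text{ in }y_1'.
\]
Their periodic coefficients can be replaced by their means, by the same argument. As $\g c'(U)|f_1|^2$ is even, these means are given by the real number $\zeta=\la^2\langle\g c'(U)|f_1|^2\cos t\rangle$. Thus, up to errors $O(\mu^{1/2}Z_*)$, we have $y_j(t)=y_j(t_0)$ for $j\neq0,1$, and
\[
y_0(t)=y_0(t_0)+\mu\zeta\int_{t_0}^t\im y_1,\qquad y_1(t)=y_1(t_0)+\mu\zeta\int_{t_0}^t\im y_0 .
\]
The integrals are real. Hence $\im y_0$ and $\im y_1$ are constant, and $y_0$, $y_1$ are affine in $\mu(t-t_0)$, up to errors of the same order.

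We use this for $|j|\le j_0$. The modes $|j|>j_0$ contribute at most $KZ_*/j_0$ to $\|V\|_*$. Letting $\mu\to0$ and then $j_0\to\infty$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:up}]
Take $[t_0,t_1]$ as in Lemma \ref{lem:low} and set $\sigma=\mu(t-t_0)$. By Young's inequality and the two lemmas,
\[
\frac{dE}{d\sigma}\le\frac54|\Gamma|E+K(1+\sigma)^2Z(t_0)^2+o(1)Z_*^2 .
\]
Since $(1+\sigma)^2e^{-5|\Gamma|\sigma/4}$ is integrable on $(0,\infty)$, this gives
\[
Z(t)^2\le K_1e^{5|\Gamma|\sigma/4}\big(Z(t_0)^2+o(1)Z_*^2\big),
\]
with $K_1\geq1$ independent of $L$. Fix $L$ such that $\sqrt{2K_1}\le e^{|\Gamma|L/8}$. For $\mu$ small, taking the supremum in $t$ allows us to absorb the last term, and we obtain
\[
Z(t)\le\sqrt{2K_1}\,e^{5|\Gamma|\sigma/8}Z(t_0).
\]
Over an interval of length $L/\mu$, $Z$ is thus multiplied by at most $e^{3|\Gamma|L/4}$. The result follows by iteration.
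\end{proof}

\subsection{Lower bound}\label{sec:low}

Choose $x_*$ with $\cos x_*=0$ and $\Gamma\sin x_*=-|\Gamma|$, and $\chi\in C_c^\infty(-1,1)$ with $\chi(0)=1$. We take the data
\begin{equation}\label{data}
v(0)=0,\qquad w(0)=\delta\,\chi\Big(\frac{x-x_*}{\mu^6}\Big),\qquad\delta=\mu^{6s}.
\end{equation}
Then $\|w(0)\|_{H^s}\le K\mu^3$, and $Z(0)\le K\delta\mu^3$ by the choice of $M$. Let
\[
\kappa_1=\tfrac78\kappa,\qquad T=\kappa_1^{-1}|\ln\delta|\le K\mu^{-1}|\ln\mu| .
\]
We have $e^{3\kappa T/4}\le\delta^{-1}$. So Proposition \ref{prop:up} and a continuity argument give, for $t\le T$ and as long as the solution exists,
\begin{equation}\label{small}
Z(t)\le K\delta\mu^3e^{3\kappa t/4}\le K\mu^3 .
\end{equation}

\begin{prop}\label{prop:low}
For $\mu$ small, the solution with data \eqref{data} does not exist on all of $[0,T]$.
\end{prop}

\begin{proof}
Suppose that it does. Let $x(t)$ be the characteristic $x'=-C$ with $x(0)=x_*$. Primes denote derivatives along it.

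\emph{Position of the characteristic.} By \eqref{ua}, \eqref{Pi} and \eqref{small}, the function $\xi(t)=x(t)+\la\tau(t)$ satisfies
\[
\xi'=-\mu\Gamma\cos\xi-\mu(\pa_t\Pi)(t,\xi)+O(\mu^{3/2}).
\]
Hence $Y=\xi+\mu\Pi(t,\xi)-x_*$ solves $Y'=-\kappa\sin Y+O(\mu^{3/2})$ with $Y(0)=0$. It follows that $Y=O(\mu^{1/2})$, and
\begin{equation}\label{rate}
-\mu\Gamma\sin\xi(t)=\kappa+O(\mu^{3/2}).
\end{equation}

\emph{The transversal wave.} Adding the two identities \eqref{r2} gives
\[
\pa_t(r_+^2+r_-^2)-\pa_x\big(C(r_+^2-r_-^2)\big)=O(r_+^2+r_-^2+v^2+\mu^{2M}).
\]
We multiply by $x-x(t)$ and integrate over $x(t)<x<x(t)+2\pi$. The boundary term is a constant multiple of $Cr_-^2(t,x(t))$, and the other terms are controlled by $Z^2$. For any interval $A\subset[0,T]$ of length at most $1$, we obtain
\begin{equation}\label{flux}
\int_Ar_-^2(t,x(t))\,dt\le K\sup_AZ^2 .
\end{equation}

\emph{The Riccati equation.} We have $v'=r_-+O(|v|)$. Therefore the term $-2bR_-^ar_-$ in \eqref{r} is removed by passing to $\tilde r=r_++2b^aR_-^av$:
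\[
\tilde r'=\big(2b^aR_+^a+O(|v|)\big)\tilde r+b\,\tilde r^2+O(|v|+r_-^2+\mu^M).
\]
Let $\mathcal P=(C^a)^{-1/2}(1+\mu\phi_+)\,\tilde r$. The weight has logarithmic derivative $-2b^aR_-^a+\mu D_+^a\phi_++O(\mu^2)$. Since $2b^a(R_+^a-R_-^a)=\pa_xC^a$, equations \eqref{phi} and \eqref{rate} give
\[
\mathcal P'=\big(\kappa+O(\mu^{3/2})\big)\mathcal P+\tilde b\,\mathcal P^2+g,\qquad |g|\le K(|v|+r_-^2+\mu^M).
\]
Here $\tilde b\ge b_0>0$, with $b_0$ independent of $\mu$, and $\mathcal P(0)\ge\delta/K$. By \eqref{small} and \eqref{flux},
\[
\int_0^Te^{-\kappa_1t}|g|\,dt\le K\delta\mu^3\sum_{l\ge0}e^{-\kappa l/8}\le K\delta\mu^2 .
\]

Set $q(t)=e^{-\kappa_1t}\mathcal P(t)-\int_t^Te^{-\kappa_1t'}|g(t')|\,dt'$. For $\mu$ small, $q(0)\ge\delta/K$. While $q>0$ we have $\mathcal P\ge e^{\kappa_1t}q>0$, and thus $q'\ge b_0e^{\kappa_1t}q^2$. So $q$ stays positive, and
\[
\frac K\delta\ge\frac1{q(0)}\ge\frac{b_0}{\kappa_1}\big(e^{\kappa_1T}-1\big)=\frac{b_0}{\kappa_1}\Big(\frac1\delta-1\Big).
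\]
This is false for small $\mu$, because $\kappa_1\to0$.
\end{proof}

\subsection{Proof of the first assertion}

Let $m\notin\mathcal N$. Proposition \ref{prop:res} provides $k$ and $\e\in I$ such that $(k/m,\e)$ is $M$-resonant. Let $u$ be the solution of Section \ref{sec:low}. Then $u(mt/\sqrt\varpi,kx)$ solves \eqref{KG}. Since $k$ is fixed, \eqref{ua} and \eqref{data} show that its data are within $K\mu$ of $(\e,0)$ in $H^{s+1}\times H^s$. By Proposition \ref{prop:low}, its lifespan is at most $K\mu^{-1}|\ln\mu|$.

Up to that time, \eqref{ua}, \eqref{small} and $\varpi=1+O(\mu^2)$ show that it stays within $K\mu|\ln\mu|$ of $\e\cos mt$ in $H^1$. In particular $\sup|u|<2\e_0$, and \eqref{blow} holds.

\subsection{Proof of the second assertion}

Taking $I$ close to $0$ and then $\mu$ small, we get blow-up data in any ball centered at $0$. It remains to show that blow-up is an open property among small data.

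We work in the original variables, where \eqref{Riem} holds with $C=c(u)$ and with $m^2$ in place of $\varpi$. For small data, conservation of $H$ gives $|u|\le\e_0$ throughout the lifespan. Hence $b\ge b_1>0$. Moreover
\[
\pa_t(R_+^2+R_-^2+2m^2u^2)-\pa_x\big(c(u)(R_+^2-R_-^2)\big)=0 .
\]
As for \eqref{flux}, the integral of $R_\mp^2$ along a characteristic of $D_\pm$, over a unit of time, is at most $KH$. Along such a characteristic we thus have $R_\pm'\ge b_1R_\pm^2-g$, where $g\geq0$ has integral at most $K_0$ over any unit of time. The constant $K_0$ is the same for all small data.

This has two consequences. First, $R_\pm$ are bounded from below on bounded time intervals. Second, if $R_+$ or $R_-$ exceeds $K_0+2/b_1$ at some point $(t_0,x_0)$, then $T_*\le t_0+1$. Indeed, otherwise $q=R_\pm-\int_t^{t_0+1}g$ would satisfy $q(t_0)>2/b_1$ and $q'\ge b_1q^2$ on $[t_0,t_0+1]$, which is impossible.

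If a small solution satisfies \eqref{blow}, then by the first point $R_+$ or $R_-$ exceeds $K_0+2/b_1$ at some time $t_0<T_*$. By continuous dependence, the same is true for all nearby data. By the second point these data have a finite lifespan, and they satisfy \eqref{blow}. This completes the proof of Theorem \ref{th}.

\appendix

\section{Floquet solutions at high frequency}\label{app}

The following is the classical WKB description of Hill's equation away from its gaps.

\begin{lem}\label{lem:Hill}
Let $p\ge1$ be an integer. There are $\rho_0>0$ and a function
\[
\nu^\sharp(\rho,\e)=\rho\,\bar c(\e)+\frac{a(\e)}\rho+\sum_{l=2}^{p+3}a_l(\e)\rho^{1-2l},
\]
with real analytic $a_l$, such that the following holds. If $\rho\ge\rho_0$, $|\e|\le\e_0$ and $\dist(2\nu^\sharp,\Z)>\rho^{-p}$, then \eqref{Hill} has a normalized Floquet solution $f$ with exponent $\nu$. Both depend analytically on $(\rho,\e)$, and
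\[
|\nu-\nu^\sharp|\le K\rho^{-p-7},\qquad|\nabla_{\rho,\e}(\nu-\nu^\sharp)|\le K\rho^{-6},\qquad\big\|\rho\g|f|^2-1\big\|_{C^1}\le K\rho^{-2}.
\]
\end{lem}

\begin{proof}
For $\Omega>0$, the function $f^\sharp=\Omega^{-1/2}\exp(i\int_0^t\Omega)$ solves
\[
f''+\big(\Omega^2-\Omega^{1/2}(\Omega^{-1/2})''\big)f=0,
\]
and $\im(\bar f^\sharp f^{\sharp\prime})=1$. We take $\Omega=\rho\g+\sum_{l=1}^{p+3}\rho^{1-2l}\Omega_l(t,\e)$. The real periodic functions $\Omega_l$ are determined recursively so that the coefficient above equals $\rho^2\g^2+1+O(\rho^{-2p-6})$. The first one is given by $2\g\Omega_1=1+\g^{1/2}(\g^{-1/2})''$, so $\langle\Omega_1\rangle=a$. We set $\nu^\sharp=\langle\Omega\rangle$.

Write a solution of \eqref{Hill} as $f=Af^\sharp+B\bar f^\sharp$, with $f'=Af^{\sharp\prime}+B\bar f^{\sharp\prime}$. On $[0,2\pi]$, the pair $(A,B)$ solves a linear system whose coefficients are $O(\rho^{-2p-7})$, with first derivatives in $(\rho,\e)$ of size $O(\rho^{-2p-6})$. In this basis the monodromy matrix is therefore
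\[
\operatorname{diag}\big(e^{2\pi i\nu^\sharp},e^{-2\pi i\nu^\sharp}\big)+O(\rho^{-2p-7}),
\]
and the first derivatives of the remainder are $O(\rho^{-2p-6})$. It has determinant $1$ and a real trace, which is analytic in $(\rho,\e)$.

By hypothesis $|\sin2\pi\nu^\sharp|\ge2\rho^{-p}$. So the trace equals $2\cos2\pi\nu$ for a real $\nu=\nu^\sharp+O(\rho^{-p-7})$, and $2\nu\notin\Z$. Differentiating the trace gives
\[
\sin(2\pi\nu)\nabla\nu=\sin(2\pi\nu^\sharp)\nabla\nu^\sharp+O(\rho^{-2p-6}).
\]
Since $\nabla\nu^\sharp=O(\rho)$, the second estimate follows.

The eigenvector for $e^{2\pi i\nu}$ satisfies $B/A=O(\rho^{-p-7})$. We normalize it by $|A|^2-|B|^2=1$ and $f(0)>0$. Then $\rho|f|^2=\rho/\Omega+O(\rho^{-7})$ in $C^1$, which gives the last estimate.
\end{proof}

\end{document}
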